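# The local Langlands conjecture for $GL(n)$, $n<p$, without Shimura varieties

Claude

*Autonomous unpublished manuscript*

## Introduction

Fix a finite extension $F$ of $\mathbb Q_p$. We write $\mathcal A(n,F)$ for the irreducible admissible representations of $GL(n,F)$ and $\mathcal G(n,F)$ for the $n$-dimensional Frobenius-semisimple Weil–Deligne representations of $F$, both up to equivalence. The supercuspidal members of the first set form $\mathcal A_0(n,F)$, and the irreducible members of the second form $\mathcal G_0(n,F)$. In [H1] Harris attached to each $\pi\in\mathcal A_0(n,F)$ a representation $\sigma(\pi)$ of the Weil group $W_F$. The main theorem of [H2] asserts that
$$\epsilon(s,\pi_1\times\pi_2,\psi)=\epsilon(s,\sigma(\pi_1)\otimes\sigma(\pi_2),\psi)$$
for supercuspidal $\pi_1,\pi_2$ of degrees prime to $p$, and hence that $\sigma$ is the local Langlands correspondence for $n<p$. This article gives a short proof of that theorem (Theorem 3.4). The same argument constructs the correspondence for $n<p$ with no algebraic geometry (Proposition 3.2).

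The conjecture has since been proved for all $n$ by Harris and Taylor [HT], by Henniart [He4], and by Scholze [Sc]. All three proofs obtain the epsilon factors from the non-Galois automorphic induction of [H2]. There a Hecke character is induced after a cyclic base change, and the result is then descended. At inert places the descent determines the Satake parameters only up to roots of unity. Harris removes this ambiguity by attaching $\ell$-adic representations to the descent, using the work of Clozel and Kottwitz [C2, Ko]. Thus even Henniart's proof, the simplest of the three, depends on base change for unitary groups and on counting points on Shimura varieties. Purely local constructions in small rank, such as Ueda's for $GL(4)$ [U], require long explicit calculations.

Our observation is that in the tame case *the ambiguity is already removed by the fact that the Hecke eigenvalues of the descent lie in a number field*. Take for example a Hecke character $\chi$ of a non-normal cubic extension. At a place inert in the quadratic resolvent, the expected Hecke polynomial is
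$$(X-\chi(w_1))(X^2-\chi(w_2)),$$
and the roots of the actual one are known up to sign. If the infinity type of $\chi$ satisfies a suitable congruence, then $\chi(w_2)$ has odd valuation at some prime, and the quadratic factor is irreducible over the coefficient field. It must then divide the actual polynomial, and the central character supplies the last root. This argument applies at places of degree one over $\mathbb Q$ for every metacyclic Galois group (§2). The functional equation takes care of the remaining places (Lemma 1.4).

Beyond the standard theory of $L$-functions and local factors, we use:

- base change of prime degree [AC];
- the rationality of cohomological cusp forms [C1], for which Betti cohomology suffices;
- the count of supercuspidal representations of degree prime to $p$ [KZ, BF, M];
- for uniqueness only, Henniart's local converse theorem [He3].

Each of these, or a stronger statement, is also behind [H2] and [He4]. We use no unitary groups, no $\ell$-adic representations, and no lemma or proposition of [H2]. To identify our correspondence with that of [H1] we must of course know something about the latter. Two formal properties suffice: its compatibility with central characters and with cyclic base change.

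Several ideas are borrowed. The plan of globalizing a monomial representation by a regular algebraic Hecke character is that of [H2]. The comparison of functional equations (Lemma 1.5) and the use of poles of local factors to define a correspondence (Lemma 3.1) are Henniart's [He1, He4]. Normalizing a descent by its central character goes back to Langlands [L], and local inductions like that of Lemma 3.3 occur in [BH]. Lemma 1.4 is a variant of the strong multiplicity one theorem of Kaczorowski and Perelli [KP]; see also [So]. The step that appears to be new is the use of rationality in the proof of Proposition 2.4.

## Notation

Class field theory is normalized so that uniformizers correspond to geometric Frobenius elements. The contragredient of $\pi$ is $\check\pi$ and its central character is $\omega_\pi$. Local factors of pairs are those of [JPS], and local factors of Weil group representations are those of [D]. The Haar measure is always self-dual for the non-trivial additive character $\psi$. On either side we put
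$$\gamma(s,\bullet,\psi)=\epsilon(s,\bullet,\psi)\,L(1-s,\check\bullet)/L(s,\bullet).$$

The letter $E$ denotes a totally imaginary number field. Hecke characters, cuspidal automorphic representations, and representations of the global Weil group $W_E$ are assumed unitary. A finite place has *degree one* if its residue field is a prime field. At an unramified place $w$, we let $P_w(\Pi)$ be the monic polynomial whose roots are the Satake parameters of the automorphic representation $\Pi$. Likewise $P_w(\Sigma)$ is the characteristic polynomial of Frobenius in the representation $\Sigma$ of $W_E$. For a Hecke character $\chi$ unramified at $w$, we write $\chi(w)$ for its value on a uniformizer.

## 1. Representations of $GL(n)$ and of the global Weil group

An isobaric automorphic representation $\Pi$ of $GL(n)_E$ is **associated** to an $n$-dimensional representation $\Sigma$ of $W_E$ if $P_w(\Pi)=P_w(\Sigma)$ for almost all finite $w$, and $\Sigma_w$ is the Langlands parameter of $\Pi_w$ for all archimedean $w$. In that case $\omega_\Pi=\det\Sigma$, and $\Sigma$ determines $\Pi$ [JS1]. The relation is preserved by contragredients and by twists. We recall three known results.

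**(1.1) Base change** [AC, III, Theorems 4.2, 5.1, 6.2]. Let $K/E$ be cyclic of prime degree $r$, with class field character $\eta$. Every isobaric sum $\Pi$ of cuspidal representations over $E$ has a base change $\Pi_K$, which is compatible with isobaric sums and with local base change at every place. If $\Pi$ is associated to $\Sigma$, then $\Pi_K$ is associated to the restriction $\Sigma|_K$.

(a) If $\Pi$ is cuspidal and $\Pi\not\simeq\Pi\otimes\eta$, then $\Pi_K$ is cuspidal. Every Galois-invariant cuspidal representation over $K$ is the base change of a cuspidal representation, which is unique up to twisting by powers of $\eta$.

(b) If $\Pi'$ is cuspidal over $K$ and not Galois-invariant, it has a cuspidal automorphic induction $\Pi$, and $\Pi_K$ is the isobaric sum of the conjugates of $\Pi'$. If $\Pi'$ is associated to $\Sigma'$, then $\Pi$ is associated to $\mathrm{Ind}_{K/E}\Sigma'$.

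Twisting by $\eta$ multiplies the central character by $\eta^n$. So (a) has the following consequence.

(c) If $r\nmid n$, base change is a bijection from the cuspidal representations of $GL(n)_E$ with central character $\omega$ to the Galois-invariant cuspidal representations of $GL(n)_K$ with central character $\omega\circ N_{K/E}$.

**(1.2) Rationality** [C1, Théorème 3.13]. Let $\Pi$ be cuspidal. Suppose that its parameter at each archimedean place has the form $\bigoplus_{i=1}^n(z/\bar z)^{a_i}$, with distinct integers $a_i$. Then a single number field contains the coefficients of $P_w(\Pi)$ for almost all $w$.

Indeed, $\Pi\otimes|\det|^{(n-1)/2}$ is regular algebraic in the sense of [C1]. Its Hecke eigenvalues are the coefficients of $P_w(\Pi)$, up to signs and integral powers of $Nw$.

**(1.3) Characters** [AT, Chapter X]. Given characters of finite order of $E_w^\times$ at finitely many finite places $w$, there is a Hecke character of finite order with these local components.

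**Lemma 1.4.** *Let $\Sigma=\mathrm{Ind}_{E'/E}\chi$, where $\chi$ is a Hecke character of an extension $E'$ of degree $n$. Let $\Pi$ be a cuspidal representation of $GL(n)_E$. Suppose that*

*(i) $\Sigma_w$ is the parameter of $\Pi_w$ for all archimedean $w$;*

*(ii) the roots of $P_w(\Pi)$ have absolute value $1$ for almost all $w$;*

*(iii) $P_w(\Pi)=P_w(\Sigma)$ for almost all $w$ of degree one.*

*Then $\Pi$ is associated to $\Sigma$.*

*Proof.* Let $S$ be a finite set of finite places containing those where $\Pi$ or $\Sigma$ ramifies and the exceptions to (ii) and (iii). Fix a finite place $w_0\notin S$, and add to $S$ the other places of the same residue characteristic. By (1.3) there is a Hecke character $\omega$ of finite order, trivial at $w_0$, and so ramified on $S$ that the Euler factors of $\Pi\otimes\omega$ and $\Sigma\otimes\omega$ there equal $1$. Put
$$D(s)=L(s,\Pi\otimes\omega)/L(s,\Sigma\otimes\omega).$$
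It suffices to prove that $D=1$. Comparing coefficients at the powers of $Nw_0$ then gives $P_{w_0}(\Pi)=P_{w_0}(\Sigma)$.

The numerator is a standard $L$-function [GJ] and the denominator is a Hecke $L$-function. Their archimedean factors agree by (i). Hence $D$ is a quotient of entire functions of order at most one, and
$$D(s)=cA^s\,\overline{D(1-\bar s)}$$
with $c\ne0$ and $A>0$. By (iii), places of degree one do not contribute to the Euler product of $D$. By (ii), the product therefore converges absolutely for $\mathrm{Re}\,s>\frac12$, and in that half-plane
$$\log D(s)=\sum_{\ell\text{ prime}}c_\ell\,\ell^{-2s}+O(1),\qquad |c_\ell|\le C,$$
for some constant $C$. With the functional equation, this shows that all zeros and poles of $D$ lie on the line $\mathrm{Re}\,s=\frac12$.

Let $\frac12+it_j$, $1\le j\le J$, be distinct zeros or poles. Put $e_j=1$ for a pole and $e_j=-1$ for a zero. As $\delta\to0^+$, the Cauchy–Schwarz inequality gives
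$$
\begin{aligned}
J\log\tfrac1\delta
&\le\sum_je_j\log\big|D(\tfrac12+\delta+it_j)\big|+O(1)\\
&\le C\Big(\sum_\ell\ell^{-1-2\delta}\Big)^{1/2}\Big(\sum_\ell\ell^{-1-2\delta}\Big|\sum_je_j\ell^{-2it_j}\Big|^2\Big)^{1/2}+O(1)\\
&=C\sqrt J\,\log\tfrac1\delta+O(1).
\end{aligned}
$$
In the last step the cross terms are bounded, because $\zeta(1+iu)$ is finite and non-zero for real $u\ne0$. Thus $J\le C^2$.

By Hadamard's theorem, $D(s)=e^{bs}R(s)$ with $R$ rational. But $D(s)=1+O(2^{-s})$ as $s\to+\infty$, which forces $b=0$ and $R=1$. ∎

The next lemma is a form of [He1, Theorem 4.1]. We recall the argument.

**Lemma 1.5** (Henniart). *Let $\Pi,\Pi'$ be cuspidal representations over $E$, associated to $\Sigma,\Sigma'$. Then for every finite place $v$ and every $\psi$,*
$$\gamma(s,\Pi_v\times\Pi'_v,\psi)=\gamma(s,\Sigma_v\otimes\Sigma'_v,\psi).$$

*Proof.* Central characters match determinants, so the two sides vary in the same way with $\psi$. We may therefore take $\psi$ to be a component of a global additive character.

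Let $S$ consist of the finite places $w\ne v$ where one of the four representations ramifies or the polynomials $P_w$ fail to match. Twist $\Pi$ and $\Sigma$ by a Hecke character of finite order that is trivial at $v$ and highly ramified on $S$. For $w\in S$, the automorphic $\gamma$-factor is now unchanged if $\Pi_w,\Pi'_w$ are replaced, before twisting, by fixed principal series with the same central characters [JS2]. The other $\gamma$-factor is unchanged if $\Sigma_w,\Sigma'_w$ are replaced by the corresponding sums of characters [D, 4.16]. So the two factors agree for $w\in S$.

At every other place $w\ne v$, both factors are the same product of abelian factors. The partial $L$-functions also agree. Dividing the two global functional equations [CP, D] leaves the equality at $v$. ∎

## 2. Automorphic induction for metacyclic extensions

Let $\tilde E/E$ be a finite Galois extension whose group $\Gamma$ is **metacyclic**: it has a cyclic normal subgroup $I$ with $\Gamma/I$ cyclic. Subgroups of $\Gamma$ are again metacyclic. Let $E'$ be the fixed field of a subgroup $H$. Put $n=[E':E]$ and $f=|\Gamma/I|$, and fix a positive multiple $N$ of $|\Gamma|$.

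**Lemma 2.1.** *Suppose that $n>1$ and that $H$ lies in no normal subgroup of prime index. Then:*

*(a) $HI=\Gamma$.*

*(b) If the image of $g\in\Gamma$ generates $\Gamma/I$, then $g$ has exactly one fixed point on $\Gamma/H$, and all its cycle lengths divide $f$.*

*(c) Some prime divisor $r_0$ of $f$ does not divide $n$.*

*Proof.* Since $\Gamma/I$ is abelian, the hypothesis gives (a). Thus $\Gamma/H=I/(I\cap H)\simeq\mathbb Z/n$. The group $\Gamma$ acts by affine maps $x\mapsto t(g)x+b(g)$, where $t:\Gamma/I\to(\mathbb Z/n)^\times$ is given by conjugation and $b$ vanishes on $H$.

Let $g$ be as in (b), and let $\ell$ be a prime dividing $n$. If $t(g)\equiv1\pmod\ell$, then $t\equiv1\pmod\ell$ on all of $\Gamma$. In that case $b$ defines a surjective homomorphism $\Gamma\to\mathbb Z/\ell$ that is trivial on $H$, contrary to hypothesis. Hence $t(g)-1$ is a unit, and $g$ has exactly one fixed point. The element $g^f\in I$ is a translation with a fixed point, so it acts trivially. This proves (b).

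For (c), take $\ell$ to be the smallest prime dividing $n$. The order of $t(g)$ modulo $\ell$ exceeds $1$ and divides both $f$ and $\ell-1$. Any prime factor $r_0$ of this order will do. ∎

We consider Hecke characters $\chi$ of $E'$ with archimedean component
$$\chi_\infty(x)=\prod_{\tau:E'\to\mathbb C}\tau(x)^{-a(\tau)},\qquad a(\tau)\in\mathbb Z,\quad a(\bar\tau)=-a(\tau).$$
For $x\equiv1$ modulo the conductor, the value of $\chi$ on the ideal $(x)$ is $\prod_\tau\tau(x)^{a(\tau)}$. Ray class groups are finite, so the values $\chi(w')$ all lie in one number field.

**Definition 2.2.** Such a character is **$N$-regular over $E$** if

(i) $a(\tau)\ne a(\tau')$ whenever $\tau\ne\tau'$ agree on $E$;

(ii) there is an embedding $\tau_1$ with $a(\tau_1)\equiv1\pmod N$, such that $a(\tau)\equiv0\pmod N$ for every other $\tau$ that agrees with $\tau_1$ on $E$.

In that case $\chi$ is also $N$-regular over any field between $E$ and $E'$. If $K\subset\tilde E$ is linearly disjoint from $E'$ over $E$, then $\chi\circ N_{E'K/E'}$ is $N$-regular over $K$. Indeed, the extensions to $E'K$ of an embedding of $K$ correspond bijectively to the extensions to $E'$ of its restriction to $E$.

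**Lemma 2.3.** *Let $\chi$ be $N$-regular over $E$, and let $L\subset\mathbb C$ be a number field containing the values $\chi(w')$. Let $w$ be a place of $E$ of degree one, above which $\chi$ is unramified, and whose residue characteristic $\ell$ is unramified in $\tilde E$ and in $L$. For $w'\mid w$ put $d(w')=[E'_{w'}:E_w]$. Then the factors of*
$$P_w(\mathrm{Ind}_{E'/E}\chi)=\prod_{w'\mid w}\big(X^{d(w')}-\chi(w')\big)$$
*are distinct and irreducible over $L$.*

*Proof.* Let $\mathrm{ord}$ be a valuation of $\overline{\mathbb Q}\subset\mathbb C$ with $\mathrm{ord}(\ell)=1$. Each embedding $\tau$ defines a place $\mathrm{ord}\circ\tau$ of $E'$. For $u\mid w$, write a power of the prime ideal $u$ as $(x)$, with $x\equiv1$ modulo the conductor. The formula for the value of $\chi$ on $(x)$ gives
$$\mathrm{ord}\,\chi(u)=\sum_{\tau\text{ defining }u}a(\tau).$$

Given $w'\mid w$, choose $\mathrm{ord}$ so that $\tau_1$ defines $w'$. Since $E_w=\mathbb Q_\ell$, only one embedding of $E$ defines $w$. So every $\tau$ defining a place above $w$ agrees with $\tau_1$ on $E$. By (ii),
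$$\mathrm{ord}\,\chi(w')\equiv1\pmod N,\qquad \mathrm{ord}\,\chi(u)\equiv0\pmod N\quad\text{for the other }u\mid w.$$
Hence the factors are distinct. Moreover $d(w')$ divides $N$, so the valuation of a root of $X^{d(w')}-\chi(w')$ has exact denominator $d(w')$. Since $\mathrm{ord}(L^\times)=\mathbb Z$, this root has degree $d(w')$ over $L$. ∎

**Proposition 2.4.** *If $\chi$ is $N$-regular over $E$, there is a cuspidal representation $\Pi$ of $GL(n)_E$ associated to $\Sigma=\mathrm{Ind}_{E'/E}\chi$.*

*Proof.* We argue by induction on $|\Gamma|$. If $n=1$ we take $\Pi=\chi$, so assume $n>1$.

*Case A: $E'$ contains a cyclic extension $K/E$ of prime degree.* By induction there is a cuspidal $\Pi'$ associated to $\Sigma'=\mathrm{Ind}_{E'/K}\chi$. By 2.2(i), its components at the different places above an archimedean place of $E$ are distinct. So $\Pi'$ is not Galois-invariant, and (1.1)(b) provides $\Pi$.

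*Case B: there is no such $K$.* Now Lemma 2.1 applies. For each prime $r\mid f$, let $K_r$ be the extension of $E$ of degree $r$ inside the fixed field of $I$. By 2.1(a) it is linearly disjoint from $E'$, so $\Sigma|_{K_r}$ is induced from the $N$-regular character $\chi\circ N_{E'K_r/E'}$. By induction there is a cuspidal $\Pi^{(r)}$ associated to $\Sigma|_{K_r}$. It is Galois-invariant because $\Sigma|_{K_r}$ is. Take $r_0$ as in 2.1(c). By (1.1)(c) there is a cuspidal $\Pi$ with
$$\Pi_{K_{r_0}}=\Pi^{(r_0)},\qquad \omega_\Pi=\det\Sigma.$$

We claim that $\Pi_{K_r}=\Pi^{(r)}$ for every other prime $r\mid f$ as well. Put $M=K_rK_{r_0}$, which has degree $r_0$ over $K_r$. The base changes of $\Pi_{K_r}$ and $\Pi^{(r)}$ to $M$ are both associated to $\Sigma|_M$, so they coincide. The second is cuspidal by (1.1)(c), hence $\Pi_{K_r}$ is cuspidal. Since $\Pi_{K_r}$ and $\Pi^{(r)}$ have the same central character, (1.1)(c) proves the claim.

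Consequently, for almost all $w$ and every prime $r\mid f$,
$$\text{the roots of }P_w(\Pi)\text{ and of }P_w(\Sigma)\text{ have the same }r\text{-th powers},\tag{2.4.1}$$
and $P_w(\Pi)=P_w(\Sigma)$ if $w$ splits in some $K_r$. The archimedean places split in $K_{r_0}$. So conditions (i) and (ii) of Lemma 1.4 hold, and it remains to verify (iii).

By 2.2(i) and (1.2), there is a number field $L$ containing the values $\chi(w')$ and the coefficients of almost all $P_w(\Pi)$. Let $w$ have degree one. Omitting finitely many places, we may assume that $P_w(\Pi)\in L[X]$ and that Lemma 2.3 and the preceding paragraph apply to $w$. We may also assume that $w$ splits in no $K_r$, so that its Frobenius element generates $\Gamma/I$. By 2.1(b), exactly one $w'\mid w$ has $d(w')=1$, and every $d(w')$ divides $f$.

Let $w'\mid w$ have $d=d(w')>1$. Choose a prime $r\mid d$ and a root $\beta$ of $X^d-\chi(w')$. By (2.4.1), $P_w(\Pi)$ has a root $\alpha$ with $\alpha^r=\beta^r$, and then $\alpha^d=\chi(w')$. As $X^d-\chi(w')$ is irreducible over $L$, it divides $P_w(\Pi)$.

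These irreducible factors are distinct, so $P_w(\Pi)$ and $P_w(\Sigma)$ have a common factor of degree $n-1$. They also have the same non-zero constant term, because $\omega_\Pi=\det\Sigma$. Therefore they are equal, and Lemma 1.4 completes the proof. ∎

## 3. Epsilon factors of pairs in the tame case

Let $v$ be a finite place of $E$, and put $F=E_v$. We say that a pair $(\rho,\pi)$ **comes from $E$** if
$$\rho=\Sigma_v\otimes|\cdot|^z,\qquad \pi=\Pi_v\otimes|\det|^z,$$
where $z\in\mathbb C$ and $\Pi$ is cuspidal and associated to $\Sigma$. Then $\pi$ is generic and $\omega_\pi=\det\rho$. Such pairs are stable under contragredients and, by (1.3), under twisting by any character of $F^\times$.

**Lemma 3.1** (cf. [He4]). *Suppose that $(\rho,\pi)$ and $(\rho',\pi')$ come from $E$, with $\rho$ and $\rho'$ irreducible. Then $\pi$ and $\pi'$ are supercuspidal, and $\pi\simeq\pi'$ if and only if $\rho\simeq\rho'$. Moreover,*
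$$L(s,\pi\times\pi')=L(s,\rho\otimes\rho'),\qquad \epsilon(s,\pi\times\pi',\psi)=\epsilon(s,\rho\otimes\rho',\psi).$$

*Proof.* Let $m(s)$ be $1$ if $\rho\otimes|\cdot|^s\simeq\rho'$, and $0$ otherwise. This is the order of the pole of $L(s,\rho\otimes\check\rho')$ at $s$. Thus $\gamma(s,\rho\otimes\check\rho',\psi)$ has order $m(s)-m(s-1)$ at $s$, and the sum of its orders at $s=0,-1,-2,\dots$ is $m(0)$.

The same calculation applies to a pair of supercuspidal representations [JPS, Proposition 8.1]. Let $\{\pi_i\}$ and $\{\pi'_j\}$ be the supercuspidal supports of $\pi$ and $\pi'$. By multiplicativity of $\gamma$-factors [JPS, Theorem 3.1], the sum of the orders of $\gamma(s,\pi\times\check\pi',\psi)$ at $s=0,-1,-2,\dots$ counts the pairs $(i,j)$ with $\pi_i\simeq\pi'_j$. Lemma 1.5 therefore gives
$$\#\{(i,j):\pi_i\simeq\pi'_j\}=m(0).$$
Taking the two pairs equal shows that $\pi$ is supercuspidal, and likewise $\pi'$. The general case then shows that $\pi\simeq\pi'$ if and only if $\rho\simeq\rho'$.

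Applying this to twists and contragredients, we see that $L(s,\pi\times\pi')$ and $L(s,\rho\otimes\rho')$ have the same poles, all simple. Each is the inverse of a polynomial in $Nv^{-s}$ with constant term $1$, so they are equal. The same holds for the contragredients. The equality of $\epsilon$-factors now follows from Lemma 1.5. ∎

We need two classical facts about degrees $n$ prime to $p$.

**(T1)** Every $\rho\in\mathcal G_0(n,F)$ is induced from a character of an extension of degree $n$, which is necessarily tamely ramified [KZ].

**(T2)** The elements of $\mathcal A_0(n,F)$ and of $\mathcal G_0(n,F)$ with a given conductor form the same finite number of orbits under unramified twisting.

The count (T2) comes from the parametrization of both sides by characters of tame extensions, together with the Jacquet–Langlands correspondence [KZ, BF, M]. It was extended to all $n$ in [He2], but we need only the tame case.

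**Proposition 3.2.** *Let $F$ be a $p$-adic field and $B$ a positive integer. There are bijections*
$$\mathcal G_0(n,F)\to\mathcal A_0(n,F),\qquad \rho\mapsto\pi(\rho)\qquad(n\le B,\ p\nmid n),$$
*which preserve $L$- and $\epsilon$-factors of pairs, commute with twists and contragredients, and satisfy $\omega_{\pi(\rho)}=\det\rho$.*

*Proof.* Let $\tilde F$ be the compositum of the finitely many tame extensions of $F$ of degree at most $B$. It is a tame Galois extension, so $\Gamma=Gal(\tilde F/F)$ is metacyclic. Put $N=|\Gamma|$.

By weak approximation and Krasner's lemma, $\tilde F=\mathbb Q_p(y)$ for a totally real algebraic number $y$. Let $\tilde E\subset\tilde F$ be the number field generated by the $\Gamma$-conjugates of $y$ and an imaginary quadratic field $K_0\subset\mathbb Q_p$. It is dense in $\tilde F$, so $\Gamma$ acts faithfully on it. Taking traces shows that $\tilde E^H$ is dense in $\tilde F^H$ for every subgroup $H$. Each $\tilde E^H$ is the compositum of $K_0$ and a totally real field. Put $E=\tilde E^\Gamma$. The inclusion $E\subset F$ defines a place $v$ with $E_v=F$, and only one place of $\tilde E$ lies above $v$.

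Let $\rho\in\mathcal G_0(n,F)$. By (T1), $\rho=\mathrm{Ind}_{F'/F}\theta$ with $F'=\tilde F^H$ for some $H$. Put $E'=\tilde E^H$. For the embeddings $\tau$ of $E'$ that extend a fixed embedding of $K_0$, choose distinct integers $a(\tau)$, one congruent to $1$ and the others to $0$ modulo $N$. Put $a(\bar\tau)=-a(\tau)$.

The resulting character $\chi_\infty$ is trivial on the totally real units, which have finite index in the units of $E'$. So it is the archimedean component of a Hecke character $\chi$ [W], and $\chi$ is $N$-regular over $E$. By (1.3) we can multiply $\chi$ by a character of finite order so that $\theta=\chi_v\,|\cdot|_{F'}^z$ for some $z\in\mathbb C$. Let $\Pi$ be given by Proposition 2.4, and set
$$\pi(\rho)=\Pi_v\otimes|\det|^z.$$

The pair $(\rho,\pi(\rho))$ comes from $E$, and $E$ is the same for all $\rho$. By Lemma 3.1, $\pi(\rho)$ is supercuspidal, and it is the only $\pi$ for which $(\rho,\pi)$ comes from $E$. Hence $\rho\mapsto\pi(\rho)$ is well defined and compatible with twists, contragredients and central characters. By the same lemma it is injective and preserves the local factors of pairs. In particular it preserves conductors, so it is surjective by (T2). ∎

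We now turn to the correspondence of [H1], with its normalization corrected as in the erratum in [H2] and its coefficients identified with $\mathbb C$. For every $p$-adic field $F$ and every $\pi\in\mathcal A_0(n,F)$ it gives an $n$-dimensional representation $\sigma(\pi)$ of $W_F$. We use only the following two properties [H1; see also BHK].

**(P1)** $\det\sigma(\pi)=\omega_\pi$.

**(P2)** Let $F_1/F$ be cyclic of prime degree, and write the base change of $\pi$ to $F_1$ as a Langlands sum of supercuspidal representations $\pi_i$. Then $\sigma(\pi)|_{W_{F_1}}\simeq\bigoplus_i\sigma(\pi_i)$.

**Lemma 3.3.** *Let $\sigma$ be any family of maps satisfying (P1) and (P2). Let $\Sigma$ and $\Pi$ be as in Proposition 2.4. Let $v$ be a finite place of $E$ with only one place of $\tilde E$ above it, and suppose that $\Sigma_v$ is irreducible. Then for every $z\in\mathbb C$,*
$$\sigma(\Pi_v\otimes|\det|^z)\simeq\Sigma_v\otimes|\cdot|^z.$$

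*Proof.* Write $\pi=\Pi_v\otimes|\det|^z$ and $\rho=\Sigma_v\otimes|\cdot|^z$. By Lemma 3.1, $\pi$ is supercuspidal. We follow the induction in Proposition 2.4. For $n=1$ the assertion is (P1).

In Case A, $\rho$ is induced from $\rho'=\Sigma'_v\otimes|\cdot|^z$, which is therefore irreducible. The base change of $\pi$ to $K_v$ is the Langlands sum of the conjugates of $\Pi'_v\otimes|\det|^z$. By (P2) and induction, the restriction of $\sigma(\pi)$ to $W_{K_v}$ contains $\rho'$. Frobenius reciprocity gives a non-zero map $\rho\to\sigma(\pi)$. It is an isomorphism, since $\rho$ is irreducible of dimension $n$.

In Case B, put $K=K_{r_0}$. Since $r_0\nmid n$, the restriction of $\rho$ to $W_{K_v}$ is irreducible. By (P2) and induction, it is isomorphic to the restriction of $\sigma(\pi)$. Hence $\sigma(\pi)\simeq\rho\otimes\eta$ for a character $\eta$ with $\eta^{r_0}=1$. By (P1) we also have $\eta^n=1$, so $\eta=1$. ∎

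**Theorem 3.4.** *Let $\sigma$ be the correspondence of [H1], or any family of maps satisfying (P1) and (P2).*

*(a) For $p\nmid n$, $\sigma$ is a bijection from $\mathcal A_0(n,F)$ to $\mathcal G_0(n,F)$. If $n_1,n_2$ are prime to $p$ and $\pi_i\in\mathcal A_0(n_i,F)$, then for every $\psi$*
$$\epsilon(s,\pi_1\times\pi_2,\psi)=\epsilon(s,\sigma(\pi_1)\otimes\sigma(\pi_2),\psi),\tag{3.4.1}$$
*and the corresponding $L$-factors are equal.*

*(b) For $n<p$, extend $\sigma$ to a bijection $\mathcal A(n,F)\to\mathcal G(n,F)$ by the Bernstein–Zelevinsky classification. Then the same identities hold for all $\pi_i\in\mathcal A(n_i,F)$ with $n_1,n_2<p$.*

*(c) The maps $\sigma$ are the only bijections $\mathcal A_0(n,F)\to\mathcal G_0(n,F)$, $n<p$, that extend local class field theory and satisfy (3.4.1).*

*Proof.* (a) Apply Proposition 3.2 with $B$ at least as large as the degrees in question. By Lemma 3.3, $\sigma(\pi(\rho))\simeq\rho$. So $\sigma$ is the inverse of the bijection $\rho\mapsto\pi(\rho)$, which preserves the local factors.

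(b) The extension sends the generalized Steinberg representation $St_a(\pi)$ to $\sigma(\pi)\otimes Sp(a)$, both centered, and sends Langlands sums to direct sums [Z, §10]. All supercuspidal representations that occur have degree less than $p$. The $\gamma$-factors are multiplicative over the supercuspidal support on one side, and over the irreducible constituents on the other. They therefore agree by (a).

The $L$-factors are multiplicative over Langlands sums and direct sums, and
$$L(s,St_a(\pi)\times St_b(\pi'))=\prod_{j=1}^{\min(a,b)}L\big(s+\tfrac{a+b}2-j,\ \pi\times\pi'\big)$$
[JPS, §§8–9]. The Clebsch–Gordan rule gives the same formula on the Weil–Deligne side. So the $L$-factors agree, and hence so do the $\epsilon$-factors.

(c) By [He3], for $n\ge2$ an element $\pi$ of $\mathcal A_0(n,F)$ is determined by the factors $\epsilon(s,\pi\times\pi',\psi)$ with $\pi'\in\mathcal A_0(m,F)$, $m<n$. Let $\sigma'$ be a second family as in (c). By induction, assume that it agrees with $\sigma$ in degrees less than $n$. Then $\pi$ and $\sigma^{-1}\sigma'(\pi)$ have the same such factors, so $\sigma'(\pi)=\sigma(\pi)$. ∎

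**Remark.** The proofs of (b) and (c) apply verbatim to the inverses of the bijections of Proposition 3.2, taken with $B=p-1$. The existence and uniqueness of the local Langlands correspondence for $n<p$ are thus obtained without [H1].

## 4. Remarks on the wild case

Nothing is claimed here about supercuspidal representations of degree divisible by $p$. The reduction by Brauer's theorem in [H2, §4] and [He4] calls for a version of Proposition 2.4 in which $\Gamma$ is an arbitrary finite local Galois group. Lemmas 1.4 and 2.3 make no use of the structure of $\Gamma$, but Lemma 2.1 can fail.

For example, let $\Gamma=S_4$, which occurs over $\mathbb Q_2$, and let $H=S_3$. A transposition lies in no proper normal subgroup and has two fixed points on $\Gamma/H$. At a place with this Frobenius class, rationality still recovers the quadratic factor of the Hecke polynomial. Two linear factors remain, however, and the central character controls only the product of their roots. Removing Shimura varieties from the general case by this method would require a way to separate such factors.
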